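\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\free}{\mathrm{free}}

\begin{document}
\title{Massive Scaling Limit of the Ising Model: Rough Domains and Kato Class Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove convergence of the spin $n$-point functions of the near-critical Ising model on the square lattice in bounded finitely connected domains, with no assumption on the regularity of the boundary. The boundary conditions are free, or plus or minus on each component. The mass may have any size and either sign, and may vary in space: it can be any signed measure in the Kato class, and this condition is sharp. The limit extends meromorphically to all complex multiples of the mass, its Taylor series is the one given by conformal perturbation theory, and it is conformally covariant once the mass is transformed as well. The main tool is a weighted bound on the inverse of the critical Kac--Ward operator, uniform over all finite subgraphs of the lattice and all spin insertions.
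\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The scaling limit of the planar Ising model at its critical point $\beta_c$ is known in great detail. Discrete complex analysis \cite{Smi,CS} has led to the convergence and conformal covariance of spin correlations \cite{CHI15}, and then of mixed correlations of all primary fields in arbitrary finitely connected domains \cite{CHI21}.

When $\beta-\beta_c$ is proportional to the mesh size, the limit is a massive theory. In the full plane its spin correlations are classical \cite{WMTB,PT}. In a domain, Park \cite{Park18} proved that they converge under four assumptions: the domain is simply connected, its boundary is smooth, the boundary condition is plus, and the mass is a negative constant (the low-temperature side). Chelkak, Izyurov and Mahfouf \cite{CIM} extended this theorem to isoradial lattices under the same restrictions, and noted that their methods do not directly give the other sign. Rough domains and both signs have been treated for FK observables and interfaces \cite{Park22,OAI}. See also \cite{Feng} for spin interfaces and \cite{Mah} for models with inhomogeneous couplings.

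The work closest to ours is that of Park, Virtanen and Webb \cite{PVW}. For a smooth mass function on a smooth simply connected domain, they construct correlations directly in the continuum, prove analyticity in the mass near the real axis, and identify the perturbation series. They point out that convergence from the lattice is not available for a non-constant mass. For constant masses of either sign they refer to further work, which we have not seen.

In this paper we remove the assumptions on the sign, constancy and regularity of the mass and on the shape of the domain. We do not solve a massive boundary value problem. Instead we show that the lattice correlations form a normal family of meromorphic functions of the mass, and identify the limit from its Taylor coefficients at the critical point. Continuation in the mass is also the strategy of \cite{PVW} in the continuum. What makes it possible on the lattice is an estimate for the critical fermion that does not depend on the boundary at all.

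\subsection{Main Results}

Let $\Omega\subset\C$ be a bounded domain whose complement has finitely many components $K_0,\ldots,K_\ell$, none of them a point, with $K_0$ unbounded. A \emph{discrete domain} is a connected open set $\Omega_\delta$ bounded by finitely many disjoint simple closed paths of the lattice $\delta(1+i)\Z^2$. The edges in its closure form a graph $\Gamma=\Gamma_\delta$.

We say that the $\Omega_\delta$ \emph{approximate} $\Omega$ if they are uniformly bounded, have $\ell+1$ boundary components, and converge to $\Omega$ in the Carath\'eodory sense. That is, each compact subset of $\Omega$ lies in $\Omega_\delta$ for small $\delta$, and each point of $\partial\Omega$ is a limit of points of $\partial\Omega_\delta$. The complementary components of $\Omega_\delta$ then correspond to the $K_j$, and their diameters are bounded below.

Given couplings $\beta_e\ge0$ on the edges of $\Gamma$, the Ising measure is proportional to $\exp\sum_e\beta_e\sigma_e$. We consider the following boundary conditions $\mathfrak b$.
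\begin{itemize}
\item \emph{Fixed}, $\mathfrak b=\eta\in\{\pm1\}^{\ell+1}$. Spins sit on the faces of $\Gamma$, the face corresponding to $K_j$ has spin $\eta_j$, and $\sigma_e$ is the product of the spins on the two sides of $e$.
\item \emph{Free}. Spins sit on the vertices of $\Gamma$, and $\sigma_e$ is the product of the spins at the ends of $e$.
\end{itemize}
For distinct points $A=\{a_1,\ldots,a_n\}\subset\Omega$, let $\sigma_A$ be the product of the spins nearest to them. In the free case we take $n$ even, since odd correlations vanish.

Identify edges with their midpoints. The \emph{discrete mass} $m_\delta$ is the signed measure with atoms
\[
m_\delta(e):=2\delta(\beta_c-\beta_e).
\]
The squares $Q_e$ of side $\delta$ centred at the midpoints tile the plane. So the scaling $\beta=\beta_c-\frac{m\delta}{2}$ of \cite{Park18} corresponds to $m$ times Lebesgue measure. Our assumption on the couplings is
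\begin{equation}\tag{K}\label{K}
\lim_{r\to0}\ \limsup_{\delta\to0}\ \sup_{z\in\C}\int_{|z'-z|\le r}\frac{d|m_\delta|(z')}{\delta+|z'-z|}=0.
\end{equation}
A finite signed measure $m$ on $\Omega$ is in the \emph{Kato class} if
\[
\lim_{r\to0}\ \sup_{z\in\C}\int_{|z'-z|\le r}\frac{d|m|(z')}{|z'-z|}=0.
\]
This is the first-order analogue of the class used for Schr\"odinger operators \cite{AS}. It contains $L^p(\Omega)$ for every $p>2$, and every measure with $|m|(B_r(z))\le Cr^\alpha$ for some $\alpha>1$. Under \eqref{K}, vague limits of $m_\delta$ are in the Kato class. Conversely, every such $m$ is the limit of its discretisation $m_\delta(e)=m(Q_e)$, which satisfies \eqref{K}.

Put $\varepsilon_e:=\delta^{-1}(\sigma_e-2^{-1/2})$. We write $\langle\sigma_A;\varepsilon_{z_1};\ldots;\varepsilon_{z_k}\rangle^{\mathfrak b}_\Omega$ for the scaling limit of the \emph{critical} joint cumulant of $\delta^{-n/8}\sigma_A,\varepsilon_{e_1},\ldots,\varepsilon_{e_k}$ as $e_j\to z_j$. It exists by \cite{CHI21}.

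\begin{thm}\label{thm:main}
Let $\Omega_\delta$ approximate $\Omega$, and let $\mathfrak b$ be fixed or free. Suppose that \eqref{K} holds and that $m_\delta\to m$ vaguely in $\Omega$. Then
\[
\delta^{-n/8}\,\E^{\mathfrak b}_{\Omega_\delta,\beta}[\sigma_{a_1}\cdots\sigma_{a_n}]\to\langle a_1,\ldots,a_n\rangle^{\mathfrak b}_{\Omega,m},
\]
locally uniformly in distinct $a_1,\ldots,a_n\in\Omega$. The limit is continuous, depends only on $\Omega$, $\mathfrak b$ and $m$, and is positive for plus and for free boundary conditions.

The function $t\mapsto\langle a_1,\ldots,a_n\rangle^{\mathfrak b}_{\Omega,tm}$ extends to a meromorphic function on $\C$ with no real poles. Its Taylor series at $0$ is
\begin{equation}\label{eq:series}
\sum_{k\ge0}\frac{1}{k!}\Big(-\frac t2\Big)^k\lim_{\zeta\uparrow1}\int\langle\sigma_A;\varepsilon_{z_1};\ldots;\varepsilon_{z_k}\rangle^{\mathfrak b}_\Omega\prod_{j=1}^k\zeta(z_j)\,dm(z_j).
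\end{equation}
Here $\zeta:\Omega\setminus A\to[0,1]$ is continuous and compactly supported, and $\zeta\uparrow1$ means that $\zeta=1$ on compact sets exhausting $\Omega\setminus A$. The integrals converge absolutely.
\end{thm}

In particular, the theorem applies to $\beta=\beta_c-\frac{m\delta}{2}$ for every real $m$, in every bounded simply connected domain. When $m<0$, the boundary is smooth and the boundary condition is plus, the limit is necessarily that of \cite{Park18}. Up to normalisation, \eqref{eq:series} is the single-copy version of the expansion in \cite{PVW}.

\begin{cor}\label{cor:cov}
Let $\varphi:\Omega\to\Omega'$ be a conformal map between two domains as above, and let $\mathfrak b'$ be the image of $\mathfrak b$. If $m$ and the push-forward $m':=\varphi_*(|\varphi'|m)$ are both in the Kato class, then
\[
\langle a_1,\ldots,a_n\rangle^{\mathfrak b}_{\Omega,m}=\prod_{j=1}^n|\varphi'(a_j)|^{1/8}\cdot\langle\varphi(a_1),\ldots,\varphi(a_n)\rangle^{\mathfrak b'}_{\Omega',m'}.
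\]
\end{cor}

Theorem \ref{thm:main} applies to all convergent sequences of masses dominated by a given Kato function. No other function of compact support has this property.

\begin{thm}\label{thm:sharp}
Let $\Omega$ be simply connected and approximated by $\Omega_\delta$. Let $M\ge0$ be an integrable function with compact support in $\Omega$ that is not in the Kato class. Then there are couplings with $|m_\delta(e)|\le\int_{Q_e}M$ and $|m_\delta|(\C)\to0$, and points $a_\delta\to a\in\Omega$, such that
\[
\liminf_{\delta\to0}\ \E^+_{\Omega_\delta,\beta}[\sigma_{a_\delta}]\big/\E^+_{\Omega_\delta,\beta_c}[\sigma_{a_\delta}]>1.
\]
\end{thm}

For example, $M(z)=(|z|\log\frac1{|z|})^{-1}$ near $0$ is square integrable and not in the Kato class. So the range $p>2$ above cannot be extended to $p=2$.

We do not treat boundary conditions that change along a boundary component, unbounded domains, or other lattices.

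\subsection{Notation}

From now on distances are measured in lattice units, so that $\Gamma\subset\Z^2$ and macroscopic distances are of order $\delta^{-1}$. Subsets of $\Omega$ and measures on $\Omega$ keep their original meaning. Balls $B_R$ with different radii are concentric unless a centre is given. We set $x:=\sqrt2-1=e^{-2\beta_c}=\tanh\beta_c$. For a function $w$ on edges, define
\[
\|w\|_*:=\sup_{z\in\C}\sum_e\frac{|w_e|}{1+|z-e|}.
\]
Note that $\sup|w|\le\|w\|_*$ and that $\|\one_{B_R}\|_*\le CR$ for $R\ge1$. A \emph{weight} is a nonnegative function on edges.

\subsubsection*{Mass Parametrisation.}
Let $x_e:=e^{-2\beta_e}$ and $\varkappa:=1$ in the fixed case, and $x_e:=\tanh\beta_e$ and $\varkappa:=-1$ in the free case. Define $V$ by
\[
x_e=x/(1+V_e).
\]
Condition \eqref{K} forces $\sup_e|\beta_e-\beta_c|\to0$, so $-\varkappa\delta V_e=m_\delta(e)(1+o(1))$ uniformly. We regard $\delta V$ as a measure. In these terms \eqref{K} reads
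\[
\lim_{r\to0}\ \limsup_{\delta\to0}\ \sup_z\|V\one_{B_{r/\delta}(z)}\|_*=0,
\]
and it implies that $\|V\|_*$ and $\delta\sum|V_e|$ are bounded. Writing $\E_c$ for the critical expectation, we have
\begin{equation}\label{eq:tilt}
\E_\beta[X]=\frac{\E_c[X\prod_e(1+V_e\xi_e)]}{\E_c[\prod_e(1+V_e\xi_e)]},\qquad \xi_e=\mathrm{const}+\frac{\varkappa}{2}\sigma_e.
\end{equation}
Indeed, $\xi_e=(1+\sigma_e)/2$ in the fixed case and $\xi_e=(1+x\sigma_e)^{-1}$ in the free case. Expectations are thus rational functions of $V$, and we allow $V$ to be complex.

\subsubsection*{Basic Correlations.}
By spin flip symmetry we assume $\eta_0=1$. Let $\E^\circ$ be the model on faces in which the outer spin is $+1$ and the spins $s_1,\ldots,s_\ell$ of the holes are summed over. For $I\subset\{1,\ldots,\ell\}$ write $s_I=\prod_{j\in I}s_j$ and $\eta_I=\prod_{j\in I}\eta_j$. The \emph{basic correlations} are
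\[
\cS_A^I(V):=\delta^{-n/8}\E^\circ[\sigma_As_I]\quad(n\ge0),\qquad \cS_A^\free(V):=\delta^{-n/8}\E^\free[\sigma_A].
\]
By Griffiths' inequalities \cite[Chapter 3]{FV}, for ferromagnetic couplings each of them is nonnegative and monotone in $V$. The value $V_e=+\infty$ amounts to deleting $e$ from $\Gamma$. For fixed boundary conditions,
\begin{equation}\label{eq:eta}
\cS_A^\eta(V):=\delta^{-n/8}\E^\eta[\sigma_A]=\frac{\sum_I\eta_I\cS^I_A(V)}{\sum_I\eta_I\cS^I_\emptyset(V)}.
\end{equation}
A \emph{correlation} $\cS$ is a basic correlation or one of the $\cS^\eta_A$.

\subsubsection*{The Critical Model.}
We use the following results of Chelkak, Hongler and Izyurov.

\begin{thm}[{\cite[Theorems 1.2, 1.3 and Section 6]{CHI21}}]\label{thm:crit}
Let $\Omega_\delta$ approximate $\Omega$, and let $\beta\equiv\beta_c$.
\begin{enumerate}
\item For fixed or free boundary conditions, $\delta^{-n/8}\E_c[\sigma_A\varepsilon_{e_1}\cdots\varepsilon_{e_k}]$ converges uniformly when the points stay away from each other and from $\partial\Omega$. The limit is continuous and does not depend on the approximation or on the directions of the edges. It is conformally covariant, with exponent $1/8$ for each spin and $1$ for each energy.
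\item The ratio of the partition functions for any two fixed boundary conditions has a positive limit, which is a conformal invariant.
\item In the unit disc with plus boundary conditions, $|z|\langle\sigma_0\varepsilon_z\rangle$ has a positive limit as $z\to0$.
\end{enumerate}
\end{thm}

By (2), the convergence in (1) also holds under $\E^\circ$ with $s_I$ inserted, and $\lim\cS^I_\emptyset(0)<1$ for $I\ne\emptyset$. For every basic correlation $\lim\cS(0)>0$, by Griffiths' inequalities and the crossing estimates of \cite{DHN}.

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We let the marked points depend on $\delta$ and converge to $a_1,\ldots,a_n$. Convergence for all such choices gives local uniformity and continuity. Since the limit will be identified, we may pass to subsequences. In particular we assume that $\delta|V|$ converges vaguely in $\Omega$.

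\emph{Basic correlations.} Apply Proposition \ref{prop:mero}, with $T=2$, to the line $tV$ and to the parabola
\[
W(t):=tV+2t(t-1)|V|.
\]
We obtain meromorphic functions $\Psi,\Phi$ on $\C$ such that $\cS(tV)\to\Psi(t)$ and $\cS(W(t))\to\Phi(t)$ for $|t|<2$ outside a discrete set. By Proposition \ref{prop:small}, the Taylor series of $\Psi$ is \eqref{eq:series}, with the cumulants of the model in question. So $\Psi$ depends on the couplings only through $m$.

For real $t\ge3/4$ the function $W(t)$ is nondecreasing in $t$, and $W(t)-V=(t-1)(V+2t|V|)$. Hence
\begin{equation}\label{eq:sandwich}
W(t)\le sV\le W(t')\quad\text{if}\quad \tfrac34\le t<1<t'\ \text{ and }\ |s-1|\le\tfrac12\min(1-t,t'-1).
\end{equation}
For small $\delta$ these couplings are all ferromagnetic. Therefore $\Phi$ is monotone on a punctured real neighbourhood of $1$, and cannot have a pole at $1$. Letting $t,t'\to1$ in \eqref{eq:sandwich} shows that $\cS(V)\to\Phi(1)$ and that $\Psi(s)\to\Phi(1)$ as $s\to1$. So $\Psi$ is regular at $1$, and $\cS(V)\to\Psi(1)$. The same argument for the real multiples of $V$ shows that $\Psi$ has no real pole and that $\Psi(t)$ is the limit for the mass $tm$.

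Either $\Phi$ is constant and equal to the critical value, or it is strictly monotone near $1$. As $\Phi\ge0$ there, $\Phi(1)>0$ in both cases. For the same reason $\lim\cS^I_\emptyset(V)<1$ when $I\neq\emptyset$.

\emph{Fixed boundary conditions.} By \eqref{eq:eta}, it remains to bound the denominator from below for real masses. It equals $2^\ell\,\mathbb P^\circ[s_j=\eta_j\text{ for all }j]$. In the Edwards--Sokal coupling \cite{Gri}, this is at least the probability that no two boundary components are connected. By the FKG inequality it is therefore at least
\[
\prod_{0\le j<j'\le\ell}\big(1-\E^\circ[s_js_{j'}]\big),\qquad s_0:=1,
\]
which has a positive limit by the previous paragraph. For plus boundary conditions, every term in the numerator has a positive limit. The Taylor series is given by Proposition \ref{prop:small}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cov}]
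Replace $m,m'$ by $tm,tm'$. By Theorem \ref{thm:crit}(1) and a change of variables in \eqref{eq:series}, the two sides have the same Taylor series. Both are meromorphic in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
There are $\theta_0>0$ and closed discs $\Delta_j$, with centres $z_j$ and radii $r_j\to0$, such that $\int_{\Delta_j}M(z)|z-z_j|^{-1}d^2z>\theta_0$. They lie in a fixed compact subset of $\Omega$ for large $j$. Fix $\theta\in(0,\theta_0)$. By truncating $M$ and multiplying by a constant, choose bounded functions $0\le h_j\le M\one_{\Delta_j}$ with
\[
\sup_{a\in\C}\int\frac{h_j(z)}{|z-a|}\,d^2z=\theta.
\]
The integral is continuous in $a$, and does not decrease when $a$ is projected onto $\Delta_j$. So the supremum is attained at some $b_j\in\Delta_j$. In particular $\int h_j\le2r_j\theta$.

The discretisation of $-h_j$ has $\|V\|_*\le C\theta$ for small $\delta$. By Proposition \ref{prop:bounded}, the function $t\mapsto\log(\langle b_j\rangle^+_{\Omega,-th_j}/\langle b_j\rangle^+_{\Omega,0})$ is holomorphic and bounded by $C$ for $|t|<c/\theta$, uniformly in $j$. For small $\theta$, Cauchy's estimates and \eqref{eq:series} give
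\[
\log\frac{\langle b_j\rangle^+_{\Omega,-h_j}}{\langle b_j\rangle^+_{\Omega,0}}=\frac12\int\frac{\langle\sigma_{b_j};\varepsilon_z\rangle^+_\Omega}{\langle b_j\rangle^+_{\Omega,0}}\,h_j(z)\,d^2z+O(\theta^2).
\]
By Theorem \ref{thm:crit}(3) and conformal covariance, the ratio under the integral is at least $c/|z-b_j|$ on $\Delta_j$ for large $j$. Fix $\theta$ small enough that the right side is at least $c\theta/4$. Pass to a subsequence along which $b_j$ converges. Now take for $m_\delta$ the discretisation of $-h_{j(\delta)}$, and $a_\delta=b_{j(\delta)}$, where $j(\delta)\to\infty$ slowly enough.
\end{proof}

\subsection{Structure of the Paper}

Section \ref{sec:fermions} expresses the correlations through the Kac--Ward operator and estimates its inverse on arbitrary subgraphs. Section \ref{sec:limit} proves convergence for small masses. Section \ref{sec:cont} continues the limit to all complex multiples of the mass. Two elementary facts about the discrete Laplacian are proved in the Appendix.

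\section{Massive Fermions}\label{sec:fermions}

In this section $\Gamma$ is any finite subgraph of $\Z^2$, except in Proposition \ref{prop:ising}. All constants are absolute.

\subsection{Bounded Domain Fermions and Discrete Analysis}

Label the directed edge from $v$ to $v+i^k$ by $(v,k)$, $k\in\Z$. Functions on directed edges are taken to be antiperiodic: $F(v,k+4)=-F(v,k)$. Norms are computed by summing over $k=0,\ldots,3$. We write $|F(v)|^2$ for the sum of $|F|^2$ over the edges leaving $v$, and $|F|_e^2$ for the sum over the two orientations of $e$. Define
\[
\hat F(v,k):=x\big(F(v,k-1)+F(v,k)+F(v,k+1)\big),\qquad UF(v,k):=\hat F(v+i^k,k).
\]
Let $y_e=\pm1$ be signs on the edges of $\Gamma$, and let $y_e=0$ off $\Gamma$. On functions supported on $\Gamma$, set
\[
D_y:=1-yU,\qquad \G_y:=D_y^{-1},\qquad \G_y^V:=(D_y+V)^{-1}.
\]
We omit $y$ when all the signs are $+1$. The entries of $\G^V_y$ are the massive fermion correlations; see \cite{Lis} for the link with s-holomorphic observables.

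We record two symmetries. The reversal $\iota F(v,k):=F(v+i^k,k+2)$ satisfies $\iota U=U^{\mathsf T}\iota$. So $y\iota$ conjugates $D_y+V$ to its transpose, and, with a bar denoting the reversed edge,
\begin{equation}\label{eq:reverse}
|\G_y^V(e,e')|=|\G_y^V(\bar e',\bar e)|.
\end{equation}
Next, multiplication of $F(v,k)$ by signs $\tau_v$ conjugates $D_y$ to $D_{y'}$, where $y'_{vv'}=\tau_vy_{vv'}\tau_{v'}$. We call this a \emph{gauge transformation}. It changes the entries of $\G_y^V$ only by signs, and preserves their cyclic products. We say that $y$ is \emph{trivial} in a ball if its product along every cycle of $\Gamma$ in the ball is $1$. A gauge transformation then makes $y=1$ on the edges of $\Gamma$ in that ball.

We use the Kac--Ward formula in the form proved in \cite[Section 1.4]{KLM}. Consider a finite graph drawn with straight edges, which may cross, and with weights $x_e$. Let $T(e,e')=x_e\exp(\frac i2\angle(e,e'))$ if $e'$ follows $e$ without backtracking, and let $T(e,e')=0$ otherwise. Then
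\begin{equation}\label{eq:KW}
\det(1-T)=\Big(\sum_{P\text{ even}}(-1)^{\#\text{crossings of }P}\prod_{e\in P}x_e\Big)^2.
\end{equation}
For the weights $y_ex/(1+V_e)$ on $\Gamma$, the phases $e^{i\pi k/4}$ conjugate $1-T$ to $(1+V)^{-1}(D_y+V)$.

To a basic correlation we attach \emph{marked faces}. For $\cS^I_A$, these are the faces $a_j$ and the holes in $I$. For $\cS^\free_A$, we mark one face next to each vertex $a_j$. We choose $y$ so that its product along a cycle is $-1$ exactly when the cycle encloses an odd number of marked faces.

\begin{prop}\label{prop:ising}
For $\Gamma=\Gamma_\delta$ and small $\delta$,
\[
\cS_A^I(V)^2=\delta^{-n/4}\frac{\det(D_y+V)}{\det(D+V)},\qquad \cS^\free_A(V)^2=\cS^\emptyset_A(V)^2\det N(V).
\]
Here $N(V)$ is an $n\times n$ matrix. Each of its entries is a sum of at most $16$ entries of $\G^V_y$ at edges incident to the $a_j$, with coefficients of modulus $x$ that do not depend on $V$. For every basic correlation, $\cS(V)^2\det(D+V)$ is a polynomial in $V$.
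\end{prop}

\begin{proof}
Let $Z$ and $Z_y$ be the generating functions of even subgraphs of $\Gamma$ with weights $x_e$ and $y_ex_e$. The low-temperature expansion gives $\E^\circ[\sigma_As_I]=Z_y/Z$. The first formula then follows from \eqref{eq:KW}.

The high-temperature expansion gives $\E^\free[\sigma_A]=Z_A/Z$, where $Z_A$ is the sum over subgraphs whose set of odd vertices is $A$. Following \cite{KLM}, add $n/2$ disjoint simple polygonal arcs, with weights $t_1,\ldots,t_{n/2}$, joining the $a_j$ in pairs. Each arc steps from $a_j$ to the centre of the adjacent marked face and otherwise follows the dual lattice. We may take $y_e=-1$ exactly on the edges crossed by the arcs.

Apply \eqref{eq:KW} to the enlarged graph, with weights $y_ex_e$ on $\Gamma$. The sum on the right has degree at most one in each $t_j$. Its coefficient of $\prod t_j$ is $Z_A$, because the crossing signs cancel the signs $y_e$. By the Schur complement formula, the left side is $Z_y^2\det(1-\mathbf tN)$. Here the matrices are indexed by the $n$ oriented arcs, $\mathbf t$ is diagonal, and $N$ accounts for the passage through $\Gamma$ from the end of one arc to the start of the next. Up to phases, that passage is given by the entries of $(1-(1+V)^{-1}yU)^{-1}(1+V)^{-1}xy=x\G^V_yy$. Comparing the coefficients of $\prod t_j^2$ gives $Z_A^2=Z_y^2\det N$.

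Finally, $\det(D+V)=Z^2\prod(1+V_e)^2$, while $Z_y\prod(1+V_e)$ and $Z_A\prod(1+V_e)$ are polynomials in $V$.
\end{proof}

The next lemma is the main estimate. It combines two known mechanisms. One is that $U$ is a contraction \cite{KLM}. The other is the integration of the square of the fermion \cite{Smi,CS}, which is also the source of the $L^2$ bound in \cite{Park18}. We apply them to \emph{tensor} squares. This will let us bound Hilbert--Schmidt norms as well as operator norms.

\begin{lem}\label{lem:square}
Let $F$ be supported on $\Gamma$, with values in a finite-dimensional real Euclidean space. Put
\[
g:=D_yF,\qquad \cE:=\sum_e|g|_e\big(|F|_e+|g|_e\big),
\]
and suppose that $\|\langle F,u\rangle\|_{\ell^2}\le\Lambda|u|$ for all vectors $u$. Then there is a function $\nu\ge0$ on vertices, with $\sum\nu\le C\cE$, such that for every vertex $z$ and every $r\ge1$,
\begin{equation}\label{eq:square}
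|F(z)|^2\le\frac{C\Lambda}{r^2}\Big(\sum_{v\in B_{Cr}(z)}|F(v)|^2\Big)^{1/2}+C\sum_{v\in B_{Cr}(z)}\frac{\nu(v)}{1+|z-v|}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Dissipation.} At each vertex decompose $F=p+q$, where
\[
p(v,k-1)+p(v,k+1)=\sqrt2\,p(v,k),\qquad q(v,k-1)+q(v,k+1)=-\sqrt2\,q(v,k).
\]
These two eigenspaces are orthogonal, and $\hat F=p-x^2q$. The function $UF$ is a rearrangement of $\hat F$, and $yUF=F-g$ on $\Gamma$. Therefore
\[
(1-x^4)\sum_v|q(v)|^2+\sum_{e\notin\Gamma}|UF|_e^2=\|F\|^2-\|F-g\|^2\le2\cE.
\]
Put $\nu_e:=|g|_e(|F|_e+|g|_e)$ for $e\in\Gamma$, and $\nu_e:=|UF|_e^2$ for $e\notin\Gamma$. Then $\nu(v):=|q(v)|^2+\sum_{e\ni v}\nu_e$ has total mass at most $C\cE$.

\emph{The current.} Write $u^2:=u\otimes u$, and give tensors the Hilbert--Schmidt norm. For an edge $e$ from $v$ to $v'=v+i^k$, set
\[
b=F(v,k),\quad b'=F(v',k+2),\quad a=\hat F(v,k+2),\quad a'=\hat F(v',k+4).
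\]
The equation $D_yF=g$ on $e$ reads $b=-y_ea'+g(v,k)$ and $b'=y_ea+g(v',k+2)$. If $e\notin\Gamma$, then $b=b'=0$ and $|a|^2+|a'|^2=\nu_e$.

Define $J(v,k):=b^2-b'^2$. It changes sign when $e$ is reversed. Whether or not $e\in\Gamma$,
\begin{equation}\label{eq:J}
J(v,k)=F(v,k)^2-\hat F(v,k+2)^2+O(\nu_e).
\end{equation}
Sum over $k$. The cross terms between $p$ and $q$ vanish by orthogonality, so
\[
\operatorname{div}J(v)=(1-x^4)\sum_kq(v,k)^2+O(\nu(v))=O(\nu(v)).
\]

For the curl, let $X(v,k):=x\sum_{j=1}^4F(v,k+j)$. By antiperiodicity, $X(v,k)=a-xb$ and $X(v',k+1)=a'+xb'$. We claim that
\[
X(v,k)^2-X(v',k+1)^2=-(1-x^2)J(v,k)+O(\nu_e).
\]
For $e\in\Gamma$, substitute $a=y_eb'+O(|g|_e)$ and $a'=-y_eb+O(|g|_e)$; the terms $b\otimes b'+b'\otimes b$ cancel. For $e\notin\Gamma$, we have $J=0$ and the left side is $a^2-a'^2$. The left side telescopes as we go anticlockwise around a unit square. Hence the curl of $J$ on that square is $O(\sum\nu_e)$, with the sum over its four sides.

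\emph{Recovering $F$.} Let $P=p(v,0)$ and $Q=p(v,2)$. Then $p(v,1)=(P+Q)/\sqrt2$ and $p(v,3)=(Q-P)/\sqrt2$. By \eqref{eq:J}, up to errors $O(|F(v)||q(v)|+\nu(v))$,
\[
J(v,0)=P\otimes P-Q\otimes Q,\qquad J(v,1)=P\otimes Q+Q\otimes P.
\]
The squared norms of these two tensors add up to $(|P|^2+|Q|^2)^2=|p(v)|^4/4$. After absorbing the error, we get
\[
|F(v)|^2\le C\big(|J(v,0)|+|J(v,1)|+\nu(v)\big).
\]

Let $\nabla_j^\pm$ be the forward and backward differences in the direction $i^j$. Then
\[
\Delta J(\cdot,0)=\nabla_0^+\operatorname{div}J-\nabla_1^-\operatorname{curl}J,\qquad \Delta J(\cdot,1)=\nabla_1^+\operatorname{div}J+\nabla_0^-\operatorname{curl}J.
\]
By Lemma \ref{lem:poisson}, $J(z,j)$ differs from a local average of $J(\cdot,j)$ by at most the last term of \eqref{eq:square}. This average has the form $\sum_ec_eF(e)\otimes F(e)$, where the sum is over directed edges in $B_{Cr}(z)$ and $|c_e|\le Cr^{-2}$. It is the matrix $\mathbf F^{\mathsf T}c\mathbf F$, where $\mathbf F$ is the map $u\mapsto\langle F,u\rangle$. Its Hilbert--Schmidt norm is at most $\|\mathbf F\|\,\|c\mathbf F\|_{HS}$, which is bounded by the first term on the right of \eqref{eq:square}.
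\end{proof}

\begin{prop}\label{prop:weighted}
In the setting of Lemma \ref{lem:square}, every weight $w$ satisfies
\begin{equation}\label{eq:hardy}
\sum_ew_e|F|_e^2\le C\|w\|_*\,\cE.
\end{equation}
The operator $D_y$ is invertible, and for all weights $w_1,w_2$,
\begin{equation}\label{eq:weighted}
\|w_1^{1/2}\G_yw_2^{1/2}\|\le C\big(\|w_1\|_*\|w_2\|_*\big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $r\to\infty$ in \eqref{eq:square} and sum against $w$. This gives \eqref{eq:hardy}, and hence the injectivity of $D_y$. Now take $g=w_2^{1/2}u$ with $\|u\|=1$. Then
\[
\cE\le\|w_2^{1/2}F\|+\|w_2\|_*\le C(\|w_2\|_*\cE)^{1/2}+\|w_2\|_*,
\]
so $\cE\le C\|w_2\|_*$. Apply \eqref{eq:hardy} with $w=w_1$.
\end{proof}

\subsection{Local Estimates for Massive Fermions}

\begin{defn}
For $L\ge1$, the pair $(y,V)$ is \emph{$L$-regular} if $\G^V_y$ exists and
\[
\|w_1^{1/2}\G^V_yw_2^{1/2}\|\le L\big(\|w_1\|_*\|w_2\|_*\big)^{1/2}\quad\text{for all weights }w_1,w_2.
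\]
In particular, the entries of $\G^V_y$ are then at most $L$ in modulus.
\end{defn}

Suppose that $V=\theta w$ for a weight $w$, and that $\mathsf Q:=(1+\theta w^{1/2}\G_yw^{1/2})^{-1}$ exists. Then
\begin{equation}\label{eq:resolvent}
\G^V_y=\G_y-\G_yw^{1/2}\,\mathsf Q\theta\,w^{1/2}\G_y.
\end{equation}
By \eqref{eq:weighted}, the pair is $L$-regular with $L=C(1+\|\mathsf Q\|\,\|w\|_*\sup|\theta|)$. If $\|V\|_*$ is small enough, the Neumann series for $\mathsf Q$ shows that $L$ is an absolute constant.

\begin{lem}\label{lem:local}
There is $c_0>0$ with the following property. Let $R\ge1$ and $\|V\one_{B_{2R}}\|_*\le c_0$. Let $F_1,\ldots,F_d$ be complex functions supported on $\Gamma$ that solve $(D_y+V)F_j=0$ in $B_{2R}$. Suppose that $\|\sum_ju_jF_j\|_{\ell^2(B_{2R})}\le\Lambda|u|$ for all $u\in\C^d$, and put $\rho_e:=\sum_j|F_j|_e^2$.
\begin{enumerate}
\item For every weight $w$, we have $\sum_{e\in B_R}w_e\rho_e\le C\|w\|_*\Lambda^2/R$.
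\item If $\Gamma$ contains all the edges in $B_{2R}$ and $y$ is trivial there, then $\rho\le C\Lambda^2/R^2$ in $B_R$.
\end{enumerate}
\end{lem}

\begin{proof}
We always have $\rho_e\le2\Lambda^2$ in $B_{2R}$, so we may assume that $R$ is large.

(1) Let $\vec F=(\operatorname{Re}F_j,\operatorname{Im}F_j)_j$, with values in $\mathbb R^{2d}$. Then $|D_y\vec F|_e=|V_e||\vec F|_e$ in $B_{2R}$. Put $H(s):=\sum_{e\in B_s}\rho_e$. Take $R\le s<s'\le2R$, with $s'-s$ larger than a suitable absolute constant. Let $\chi$ be a cutoff on edges, equal to $1$ in $B_s$ and to $0$ outside $B_{(s+s')/2}$, with Lipschitz constant $C/(s'-s)$.

Apply Lemma \ref{lem:square} to $F=\chi\vec F$, with the same $\Lambda$. Since $g=\chi D_y\vec F-y[U,\chi]\vec F$,
\[
\cE\le C\sum_e|V_e||F|_e^2+\frac{CH(s')}{s'-s}.
\]
By \eqref{eq:hardy}, the first term is at most $Cc_0\cE$. For small $c_0$ we obtain
\begin{equation}\label{eq:caccioppoli}
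\cE\le CH(s')/(s'-s).
\end{equation}
Now sum \eqref{eq:square} over the $O(R^2)$ vertices in the support of $F$. By the Cauchy--Schwarz inequality,
\[
\|F\|^2\le C\Lambda Rr^{-1}\|F\|+Cr\cE.
\]
Take $r=c(s'-s)$ with $c$ small. This gives
\[
H(s)\le\tfrac18H(s')+C\Lambda^2R^2/(s'-s)^2.
\]
The same inequality holds when $s'-s$ is bounded, because $H(s)\le C\Lambda^2R^2$. Iterating it along $s_j=2R-2^{-j-1}R$ yields
\[
H(3R/2)\le C\Lambda^2\sum_{j\ge0}8^{-j}4^j\le C\Lambda^2.
\]
So \eqref{eq:caccioppoli} with $s=R$ and $s'=3R/2$ gives $\cE\le C\Lambda^2/R$. The claim follows from \eqref{eq:hardy}.

(2) After a gauge transformation, $y=1$ in $B_{2R}$. Let $F=\sum u_jF_j$ with $|u|=1$, so that $(1-U)F=-VF$ in $B_{2R}$. Let $d(z)$ be the distance from $z$ to $\partial B_{2R}$, and let $\mu:=\max_{z\in B_{2R-2}}d(z)|F(z)|$. If $d(z)$ is large, Lemmas \ref{lem:poisson} and \ref{lem:symbol} with $r=cd(z)$ give
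\[
|F(z)|\le\frac{C\Lambda}{d(z)}+C\sum_{e\in B_{d(z)/2}(z)}\frac{|V_e||F|_e}{1+|z-e|}\le\frac{C\Lambda+Cc_0\mu}{d(z)}.
\]
If $d(z)$ is bounded, the same bound follows from $|F(z)|\le\Lambda$. For small $c_0$ we conclude that $\mu\le C\Lambda$. Take the supremum over $u$.
\end{proof}

\begin{lem}\label{lem:compare}
Suppose that $(1,V)$ and $(y,V)$ are $L$-regular and that $\|V\one_{B_{2R}}\|_*\le c_0$. Suppose also that $R$ exceeds an absolute constant and that $y=1$ on the edges of $\Gamma$ in $B_{6R}$. Then for every weight $w$,
\[
\sum_{e\in B_R}w_e\,|\G^V_y(e,e)-\G^V(e,e)|\le CL^2\|w\|_*.
\]
If $\Gamma$ contains all the edges in $B_{2R}$, then also $|\G^V_y(e,e')-\G^V(e,e')|\le CL^2/R$ for $e,e'\in B_R$.
\end{lem}

\begin{proof}
Let $\chi$ equal $1$ in $B_{4R}$ and $0$ outside $B_{5R}$, with Lipschitz constant $C/R$. Since $D_y\chi=D\chi$,
\[
\G_y^V\chi-\chi\G^V=\G^V_y[\chi,D]\G^V.
\]
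The commutator has norm at most $C/R$ and involves only edges in $\mathcal A=B_{6R}\setminus B_{3R}$. By \eqref{eq:reverse}, for $e,e'\in B_R$,
\[
|\G^V_y(e,e')-\G^V(e,e')|\le\frac CR\,\|\G^V_y(e,\cdot)\|_{\ell^2(\mathcal A)}\,\|\G^V(\bar e',\cdot)\|_{\ell^2(\mathcal A)}.
\]
The columns of $\G^V_y$ indexed by $\mathcal A$ satisfy the assumptions of Lemma \ref{lem:local} with $\Lambda=CLR$, and so do those of $\G^V$. Part (1) of that lemma and the Cauchy--Schwarz inequality give the first claim. Part (2) gives the second.
\end{proof}

\section{Discrete Analysis: Scaling Limit}\label{sec:limit}

Now $\Gamma=\Gamma_\delta$, $\delta$ is small, and $y$ is the sign function of a basic correlation. Constants may depend on $\Omega$, on $n$, on a bound for $\operatorname{diam}\Omega_\delta$, and on a lower bound for the distances of the $a_j$ to each other and to $\partial\Omega$.

\subsection{Analysis near the Singularities}

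\begin{lem}\label{lem:trace}
Suppose that $(1,V)$ and $(y,V)$ are $L$-regular, and that $\|V\one_{B_{r_0/\delta}(z)}\|_*\le c_0$ for some $r_0>0$ and all $z$. Then for every weight $w$,
\[
\sum_ew_e\,|\G^V_y(e,e)-\G^V(e,e)|\le C(r_0)L^2\|w\|_*.
\]
\end{lem}

\begin{proof}
Fix a small $r_1>0$, and first let $|e-a_j|\le r_1/\delta$. Put $R=|e-a_j|/7$. If $R$ is large, then $B_{6R}(e)$ lies in $\Omega_\delta$ and contains no marked face, so $y$ is trivial there. The second part of Lemma \ref{lem:compare} then gives
\[
|\G^V_y(e,e)-\G^V(e,e)|\le CL^2/(1+|e-a_j|).
\]
For bounded $R$, this holds because the entries are at most $L$. These edges therefore contribute at most $CL^2\|w\|_*$.

Cover the remaining edges by a bounded number of balls $B_R$ with $R=c/\delta$. Take $c$ so small that the balls $B_{6R}$ stay away from $A$ and have smaller diameter than every hole. A cycle in $B_{6R}$ then encloses no marked face, so $y$ is trivial there. Apply the first part of Lemma \ref{lem:compare} to each ball.
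\end{proof}

\begin{prop}\label{prop:bounded}
There are $c_*,C>0$ such that, for small $\delta$, every correlation is holomorphic, bounded by $C$ and $C$-Lipschitz for $\|\cdot\|_*$ on the complex ball $\|V\|_*<c_*$. On this ball, basic correlations satisfy
\[
|\log(\cS(V)/\cS(0))|\le C\|V\|_*.
\]
\end{prop}

\begin{proof}
For small $c_*$, both pairs are $C$-regular throughout the ball. For any smooth path $V(t)$ we have
\begin{equation}\label{eq:logder}
\frac d{dt}\log\frac{\det(D_y+V(t))}{\det(D+V(t))}=\sum_eV'_e(t)\big(\G^{V(t)}_y(e,e)-\G^{V(t)}(e,e)\big),
\end{equation}
where the sum is over directed edges. Along the segment from $0$ to $V$, Lemma \ref{lem:trace} bounds this by $C\|V\|_*$. This proves the last claim for $\cS^I_A$.

By \eqref{eq:resolvent} and \eqref{eq:weighted}, the entries of $N(V)$ are bounded and differ from those of $N(0)$ by $O(\|V\|_*)$. Also, $\det N(0)=(\cS_A^\free(0)/\cS^\emptyset_A(0))^2$ has a positive limit. The claim for $\cS_A^\free$ follows after decreasing $c_*$.

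The denominator in \eqref{eq:eta} has a positive limit at $V=0$, by Theorem \ref{thm:crit}(2). So it stays away from $0$ on a smaller ball. The Lipschitz bound follows from Cauchy's estimates after halving $c_*$.
\end{proof}

\subsection{Bulk Convergence}

Write $\partial_e$ for $\partial/\partial V_e$, and set
\[
\Pi(e_1,\ldots,e_k):=\delta\sum_{\pi\in S_k}\prod_{j=1}^{k-1}\frac1{1+|e_{\pi(j)}-e_{\pi(j+1)}|}.
\]

\begin{lem}\label{lem:path}
Let $K\subset\Omega\setminus A$ be compact and let $k\ge1$. For every correlation and all edges $e_1,\ldots,e_k$ in $K$, not necessarily distinct,
\begin{equation}\label{eq:path}
|\partial_{e_1}\cdots\partial_{e_k}\cS(0)|\le C(K,k)\,\Pi(e_1,\ldots,e_k).
\end{equation}
\end{lem}

\begin{proof}
We first show that for $e,e'$ in $K$, and $e''$ incident to some $a_j$,
\begin{equation}\label{eq:pointwise}
|\G_y(e,e')|\le\frac C{1+|e-e'|},\qquad |\G_y(e,e'')|+|\G_y(e'',e)|\le C\delta^{1/2}.
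\end{equation}
The same proof applies to $\G$. For the first bound we may assume that $R=c|e-e'|$ is large. Here $c$ is chosen so that $B_{2R}(e)$ and $B_{2R}(e')$ are disjoint, lie in $\Omega_\delta$ and contain no marked face. Apply Lemma \ref{lem:local}(2) in $B_{2R}(e)$ to the columns indexed by $B_{2R}(e')$, for which $\Lambda=CR$. It gives $\|\G_y(e,\cdot)\|_{\ell^2(B_{2R}(e'))}\le C$. By \eqref{eq:reverse}, the column $\G_y(\cdot,\bar e)$ obeys the same bound. A second application, in $B_{2R}(e')$, gives $C/R$.

For the second bound take $R=c/\delta$. By \eqref{eq:weighted}, the column $\G_y(\cdot,e'')$ has norm at most $CR^{1/2}$ on $B_{2R}(e)$. Apply Lemma \ref{lem:local}(2) and \eqref{eq:reverse}.

Now consider the logarithm of the ratio of determinants. Its derivative $\partial_{e_1}\cdots\partial_{e_k}$ at $0$ is a signed sum, over orderings and orientations, of terms
\[
\G_y(e_1,e_2)\cdots\G_y(e_k,e_1)-\G(e_1,e_2)\cdots\G(e_k,e_1).
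\]
Let $R=c/\delta$, with $c$ small. If some $e_j$ lies outside $B_R(e_1)$, then one link of the cycle has length at least $R/k$. By \eqref{eq:pointwise}, each product is then $O(\Pi)$. Otherwise, make a gauge transformation so that $y=1$ in $B_{6R}(e_1)$. By Lemma \ref{lem:compare}, corresponding factors differ by $O(\delta)$, and the difference is $O(\Pi)$ by telescoping.

The derivatives of an entry of $N$ are sums of open chains $\G_y(e'',e_1)\cdots\G_y(e_k,e''')$, with $e'',e'''$ incident to $A$. These are $O(\Pi)$ by \eqref{eq:pointwise}.

Finally, $\delta\le C/(1+|e-e'|)$ for all edges of $\Gamma$. So a product of $\Pi$'s over the blocks of a partition of $e_1,\ldots,e_k$ is $O(\Pi(e_1,\ldots,e_k))$. By the chain rule, the bound \eqref{eq:path} is inherited by holomorphic functions of quantities that satisfy it. Proposition \ref{prop:ising} and \eqref{eq:eta} express every correlation in this way, and the values at $V=0$ stay away from the singularities of the functions involved.
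\end{proof}

\begin{lem}\label{lem:bulk}
Let $V$ be real, satisfy \eqref{K}, and be supported in a fixed compact subset of $\Omega\setminus A$. Suppose that $-\varkappa\delta V\to m$ weakly. Then for every correlation and every $k$,
\[
\frac{d^k}{dt^k}\cS(tV)\Big|_{t=0}\to\Big(-\frac12\Big)^k\int\langle\sigma_A;\varepsilon_{z_1};\ldots;\varepsilon_{z_k}\rangle_\Omega\,dm^{\otimes k},
\]
and the integral converges absolutely. For $\cS^I_A$, the cumulants are those of $\sigma_As_I$ under $\E^\circ$.
\end{lem}

\begin{proof}
The left side is $\sum V_{e_1}\cdots V_{e_k}\partial_{e_1}\cdots\partial_{e_k}\cS(0)$. By \eqref{eq:tilt}, for distinct edges the derivative is the critical joint cumulant of $\delta^{-n/8}\sigma_A$ and $\xi_{e_1},\ldots,\xi_{e_k}$. By Theorem \ref{thm:crit}, it equals
\[
(\varkappa\delta/2)^k\big(\langle\sigma_A;\varepsilon_{z_1};\ldots;\varepsilon_{z_k}\rangle_\Omega+o(1)\big),
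\]
uniformly away from the diagonals. So the sums converge once a continuous cutoff near the diagonals is inserted. By Lemma \ref{lem:path}, it remains to bound the sum of $|V_{e_1}\cdots V_{e_k}|\,\Pi$ over tuples in which two edges are within distance $r/\delta$.

Fix $r'>0$ and one of the paths $\pi$ in the definition of $\Pi$. Summing over the edges in order, the tuples with a link shorter than $r'/\delta$ contribute at most
\[
C\Big(\delta\sum|V_e|\Big)\|V\|_*^{k-2}\sup_z\|V\one_{B_{r'/\delta}(z)}\|_*.
\]
By \eqref{K}, this is small when $r'$ is small. On the other tuples the kernel is at most $C(r')\delta^k$. They contribute at most $C(r')\sup_z\delta\sum_{B_{r/\delta}(z)}|V_e|\le C(r')r$.

The same bounds hold in the continuum, with $|m|$ in place of $\delta|V|$. This gives absolute convergence and allows the cutoff to be removed.
\end{proof}

\subsection{Analysis near the Boundary}

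Under Carath\'eodory convergence, the part of $V$ outside a large compact set need not have small norm. We remove it using monotonicity for one sign and analyticity for the other.

\begin{prop}\label{prop:small}
Let $V$ be real and satisfy \eqref{K}, with $\|V\|_*\le c_*/4$ and $-\varkappa\delta V\to m$ vaguely in $\Omega$. Then for every correlation, the limits in \eqref{eq:series} exist and $\cS(tV)$ converges to the sum of that series for $|t|<2$.
\end{prop}

\begin{proof}
Let $\zeta$ be a cutoff as in Theorem \ref{thm:main}. By Lemma \ref{lem:bulk} and Proposition \ref{prop:bounded}, $\cS(t\zeta V)$ converges for $|t|<2$ to a function $\Psi_\zeta(t)$. It is bounded by $C$, and it is given by \eqref{eq:series} without the limits. It does not depend on the approximation of $\Omega$.

Take any subsequence along which $\delta|V|$ converges vaguely in $\Omega$, say to $\bar m$. By \eqref{K}, $\bar m$ is finite and has no atoms. We claim that along this subsequence, for real $t\in[-1,1]$,
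\begin{equation}\label{eq:cutoff}
\lim_{\zeta\uparrow1}\ \limsup_{\delta\to0}|\cS(tV)-\Psi_\zeta(t)|=0.
\end{equation}
The claim shows that $\Psi_\zeta(t)$ converges as $\zeta\uparrow1$, and that $\cS(tV)$ converges to the same limit along the subsequence. This limit does not depend on the subsequence, so the whole sequence converges. Vitali's theorem extends both statements to $|t|<2$ and to the Taylor coefficients. By \eqref{eq:eta} it suffices to prove the claim for basic correlations, and we may take $t=1$.

Exhaust $\Omega$ by relatively compact smooth subdomains of the same connectivity, and discretise them. By moving along the exhaustion slowly enough, we obtain discrete domains $\Omega'_\delta\subset\Omega_\delta$ that approximate $\Omega$, with graphs $\Gamma'\subset\Gamma$ such that
\[
\limsup_{\delta\to0}\ \delta\sum_{e\in\Gamma'}(1-\zeta(e))|V_e|\le\int_\Omega(1-\zeta)\,d\bar m.
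\]
Write $V=\zeta V+V^{\mathrm{mid}}+V^{\mathrm{out}}$, where $V^{\mathrm{out}}$ is the restriction of $V$ to $\Gamma\setminus\Gamma'$. For every $r>0$,
\[
\|V^{\mathrm{mid}}\|_*\le\sup_z\|V\one_{B_{r/\delta}(z)}\|_*+r^{-1}\delta\sum_e|V^{\mathrm{mid}}_e|.
\]
So $\limsup_\delta\|V^{\mathrm{mid}}\|_*\to0$ as $\zeta\uparrow1$. By the Lipschitz bound, we may drop $V^{\mathrm{mid}}$.

Let $V^{\mathrm{out}}_\pm$ be the positive and negative parts of $V^{\mathrm{out}}$. The functions
\[
(u,u')\mapsto\cS(\zeta V+uV^{\mathrm{out}}_++u'V^{\mathrm{out}}_-)
\]
are holomorphic and uniformly bounded for $|u|,|u'|<2$. Let $u,u'\in[0,1]$. By monotonicity, the value lies between $\cS(\zeta V)$ and the value obtained by putting $V=+\infty$ on $\Gamma\setminus\Gamma'$. The latter is the correlation $\cS(\zeta V)$ of the domain $\Omega'_\delta$. Both bounds converge to $\Psi_\zeta(1)$.

By Vitali's theorem, the functions converge to the constant $\Psi_\zeta(1)$ on the whole bidisc. Taking $(u,u')=(1,-1)$ proves \eqref{eq:cutoff}.
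\end{proof}

\section{Continuation in the Mass}\label{sec:cont}

\subsection{Uniform Compactness}

\begin{lem}\label{lem:compact}
Let $w$ be a weight satisfying \eqref{K}, and let $\epsilon>0$. There is $d\in\mathbb N$ such that for small $\delta$ and all signs $y$,
\[
w^{1/2}\G_yw^{1/2}=\mathsf E+\mathsf H,\qquad\|\mathsf E\|\le\epsilon,\qquad\operatorname{rank}\mathsf H\le d.
\]
\end{lem}

\begin{proof}
Partition the edges into squares of side $R=r/\delta$, and split the operator into the corresponding blocks. Each square is within distance $10R$ of a bounded number of others. By \eqref{eq:weighted}, the sum of the blocks for such pairs has norm at most $C\sup_z\|w\one_{B_R(z)}\|_*$. For small $r$, this is at most $\epsilon/2$.

Let $Q,Q'$ be any other pair of squares, and let $B_{2R}$ be concentric with $Q$. The columns of $\G_yw^{1/2}$ indexed by $Q'$ solve $D_yF=0$ in $B_{2R}$. By \eqref{eq:weighted}, Lemma \ref{lem:local} applies to them with $\Lambda^2=CR\|w\|_*$. Part (1) bounds the Hilbert--Schmidt norm of the block by $C\|w\|_*$.

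The number of blocks is bounded in terms of $r$, so the sum of these blocks has bounded Hilbert--Schmidt norm. It therefore has a bounded number of singular values above $\epsilon/2$. Let $\mathsf H$ be the corresponding part of its singular value decomposition.
\end{proof}

\subsection{Meromorphic Continuation}

\begin{prop}\label{prop:mero}
Let $V(t)=tV^{(1)}+t^2V^{(2)}$, where the $V^{(j)}$ are real and satisfy \eqref{K}, and the $\delta V^{(j)}$ converge vaguely in $\Omega$. For every basic correlation there is a meromorphic function $\Phi$ on $\C$ with the following properties.
\begin{enumerate}
\item $\cS(V(t))\to\Phi(t)$ for $t$ near $0$.
\item For every $T>0$, every subsequence has a further subsequence along which $\cS(V(t))\to\Phi(t)$ for all $|t|<T$ outside a discrete subset of this disc.
\end{enumerate}
\end{prop}

\begin{proof}
For small real $t$, Proposition \ref{prop:small} gives convergence. Proposition \ref{prop:bounded} and Vitali's theorem extend it to small complex $t$. This defines $\Phi$ near $0$.

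Fix $T$. Put $w=|V^{(1)}|+|V^{(2)}|$ and write $V(t)=\theta(t)w$, where $\theta(0)=0$ and $|\theta(t)|\le C_T$ for $|t|<T$. Apply Lemma \ref{lem:compact} with $\epsilon=1/(2C_T)$, and set
\[
\mathsf K(t):=(1+\theta(t)\mathsf E)^{-1}\theta(t)\mathsf H,\qquad\Delta_y(t):=\det(1+\mathsf K(t)).
\]
The operator $\mathsf K(t)$ has bounded rank and bounded norm. So $\Delta_y$ is holomorphic and uniformly bounded in the disc, and $\Delta_y(0)=1$. Moreover,
\begin{equation}\label{eq:factor}
\det(D_y+V(t))=\det D_y\cdot\det(1+\theta(t)\mathsf E)\cdot\Delta_y(t),
\end{equation}
and the first two factors do not vanish. Cramer's rule, on the sum of the ranges of $\mathsf K(t)$ and its adjoint, gives
\[
\big\|(1+\theta(t)w^{1/2}\G_yw^{1/2})^{-1}\big\|\le C/|\Delta_y(t)|.
\]
Define $\Delta_1$ in the same way for the signs $y\equiv1$. Pass to a subsequence along which $\Delta_1$ and $\Delta_y$ converge locally uniformly. The limits equal $1$ at $0$, so their zeros form a discrete subset $\Sigma$ of the disc, and $0\notin\Sigma$.

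Consider a compact subset of $\{|t|<T\}\setminus\Sigma$. By \eqref{eq:resolvent}, the pairs $(1,V(t))$ and $(y,V(t))$ are $L$-regular on it for small $\delta$, with $L$ independent of $\delta$. By \eqref{K}, Lemma \ref{lem:trace} applies with a fixed $r_0$. So the logarithmic derivative \eqref{eq:logder} is bounded there, and so are the entries of $N(V(t))$. The complement of $\Sigma$ is connected. Integrating from $0$ and using Proposition \ref{prop:ising}, we find that $\cS(V(t))$ is locally uniformly bounded off $\Sigma$. By Vitali's theorem, it converges there to a holomorphic continuation of $\Phi$.

By Proposition \ref{prop:ising} and \eqref{eq:factor}, the function $\cS(V(t))^2\Delta_1(t)$ is holomorphic in the whole disc. It is uniformly bounded on a small circle around each point of $\Sigma$, hence also inside that circle. So $\Phi^2\lim\Delta_1$ is bounded near each point of $\Sigma$, and $\Phi$ has at most a pole there. Since $T$ is arbitrary and meromorphic continuation is unique, $\Phi$ extends to $\C$.
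\end{proof}

\appendix
\section{Harmonicity Estimates}

Let $\Delta$ be the nearest-neighbour Laplacian on $\Z^2$.

\begin{lem}\label{lem:poisson}
For each $r\ge1$ there is a real function $\omega$ on $\Z^2$, supported in $B_{Cr}(0)$ and with $|\omega|\le Cr^{-2}$, with the following property. Let $u$ and $p_1,\ldots,p_d$ take values in a normed space. Suppose that $\Delta u=\sum_j\nabla^{(j)}p_j$ in $B_{Cr}(z)$, where each $\nabla^{(j)}$ is one of the differences $\nabla^\pm_0,\nabla^\pm_1$. Then
\[
\Big|u(z)-\sum_v\omega(v)u(z+v)\Big|\le C\sum_j\sum_{|v|\le Cr+1}\frac{|p_j(z+v)|}{1+|v|}.
\]
\end{lem}

\begin{proof}
The potential kernel $\mathfrak a$ satisfies $\Delta\mathfrak a=\one_{\{0\}}$ and $\mathfrak a(v)=c_1\log|v|+c_2+O(|v|^{-2})$ \cite[Section 4.4]{LL}. In particular $|\nabla\mathfrak a(v)|\le C/(1+|v|)$. Let $\chi$ be a smooth cutoff at scale $r$, equal to $1$ in $B_{3r}(0)$ and to $0$ outside $B_{6r}(0)$. Put
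\[
\mathfrak a_r:=\chi\cdot(\mathfrak a-c_1\log r-c_2).
\]
The second factor is bounded where $\chi$ is not locally constant. Hence $|\nabla\mathfrak a_r(v)|\le C/(1+|v|)$, and $\omega:=\one_{\{0\}}-\Delta\mathfrak a_r$ is $O(r^{-2})$. Sum $u(z+v)\Delta\mathfrak a_r(v)$ by parts.
\end{proof}

\begin{lem}\label{lem:symbol}
View functions on directed edges as $\C^4$-valued functions on $\Z^2$. There are translation-invariant operators $P_0,P_1$ of finite range such that
\[
\Delta=(\nabla_0^+P_0+\nabla_1^+P_1)(1-U).
\]
\end{lem}

\begin{proof}
The symbol of $1-U$ is a $4\times4$ matrix of trigonometric polynomials in $(\phi_0,\phi_1)$. Its determinant is
\[
(1+x^2)^2-2x(1-x^2)(\cos\phi_0+\cos\phi_1)=4x^2(2-\cos\phi_0-\cos\phi_1),
\]
which is $-2x^2$ times the symbol of $\Delta$. At $\phi_0=\phi_1=0$ the symbol has eigenvalues $0,0,1+x^2,1+x^2$, so its adjugate vanishes there. Each entry of the adjugate therefore lies in the ideal generated by $e^{i\phi_0}-1$ and $e^{i\phi_1}-1$. Multiplying the symbol on the left by its adjugate gives the claim.
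\end{proof}

\end{document}
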